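\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage{algorithm,algorithmic}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Inn}{Inn}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\newcommand{\F}{\mathbb{F}}
\newcommand{\GI}{\mathsf{GI}}
\newcommand{\GA}{\mathsf{GA}}
\newcommand{\SI}{\mathsf{SI}}
\newcommand{\SA}{\mathsf{SA}}

\title{A polynomial-time randomized reduction from isomorphism to asymmetry for arbitrary permutation groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Schweitzer showed that tournament isomorphism reduces in randomized polynomial time to tournament asymmetry. His proof depends on the solvability of the groups involved. We prove the corresponding theorem for strings under arbitrary permutation groups: string isomorphism reduces in randomized polynomial time to deciding whether a string has a non-trivial automorphism in a given group.

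Consequently graph isomorphism, coset intersection and the computation of set stabilizers all reduce to deciding whether two permutation groups intersect trivially. To our knowledge, no reduction from isomorphism to asymmetry was known for an isomorphism problem that is at least as hard as graph isomorphism.
\end{abstract}

\section{Introduction}

An object is asymmetric if the identity is its only automorphism. Testing asymmetry of graphs ($\GA$) reduces to testing isomorphism of graphs ($\GI$), and it is an old question whether the converse holds~\cite{KST}. Schweitzer~\cite{Sch} proved the converse for tournaments, by a randomized polynomial-time Turing reduction. He first uses the asymmetry oracle to find an invariant partition of the vertices. He then recurses on the parts and on the quotient, and combines the answers with Luks's algorithm~\cite{Luks82}. This last step requires that the parts and the quotient have solvable automorphism groups. He identifies this requirement as the obstacle to treating other objects.

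In this paper we remove the solvability requirement. We work with strings under a permutation group, the setting of the algorithms of Luks and Babai~\cite{Luks82,Babai}. A string is a map $x$ from a finite set $\Omega$ to a set of colors. Given $\Gamma\le\Sym(\Omega)$ by generators, the \emph{string isomorphism problem} $\SI$ asks whether some element of $\Gamma$ maps a string $x$ to a string $y$. The \emph{string asymmetry problem} $\SA$ asks whether the stabilizer $\Aut_\Gamma(x)$ of $x$ in $\Gamma$ is trivial. Graphs and tournaments on $V$ are strings on $V^2$ under the group $\Sym(V)$.

Our main result (Theorem~\ref{thm:main}) is that an oracle for $\SA$ suffices to compute $\Aut_\Gamma(x)$ in randomized polynomial time, for every group $\Gamma$ and every string $x$. Hence $\SI$ and $\SA$ are equivalent under randomized Turing reductions, and $\GI$ reduces to $\SA$. As in~\cite{Sch}, inputs and queries are objects of the same class. Here that class is larger, and the queries are strings with a group even if the input is a graph or a tournament. In particular, we do not prove that $\GI$ reduces to $\GA$.

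The first ingredient strengthens the sampling technique of~\cite{Sch}. In place of an invariant partition, we extract from the oracle a non-trivial normal subgroup of the unknown automorphism group (Section~\ref{sec:normal}).

The second ingredient replaces divide and conquer. It suffices to find one proper subgroup of $\Gamma$ that contains $\Aut_\Gamma(x)$, since this can be repeated. For that purpose we may exchange $x$ for any object that has more automorphisms, as long as $\Gamma$ does not fix it. We use derivations into irreducible modules, whose stabilizers can be presented to the oracle (Section~\ref{sec:probes}). A normal subgroup of such a stabilizer yields either the desired subgroup or a derivation into a module on which $\Gamma$ acts with a larger kernel (Sections~\ref{sec:marks} and~\ref{sec:advance}). The resulting algorithm never branches (Section~\ref{sec:main}). It depends on the classification of finite simple groups.

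\subsection{Related work}

\emph{(Asymmetry)} For graph asymmetry we refer to~\cite{KST}. Group-theoretic generalizations of graph isomorphism were studied by Hoffmann~\cite{Hoffmann} and Luks~\cite{Luks93}. String isomorphism is polynomial-time equivalent to coset intersection and to computing set stabilizers, intersections and centralizers~\cite{Luks93}. Miyazaki~\cite{Miyazaki} compared coset intersection with the problem of deciding whether two permutation groups intersect non-trivially, as an analogue of the question about $\GI$ and $\GA$. We show that these two problems are equivalent under randomized reductions.

\emph{(Isomorphism)} Babai's algorithm~\cite{Babai} solves $\SI$ in quasipolynomial time. Recent preprints give the bounds $n^{O(\log n)}$~\cite{HJ} and $2^{o(\log^2n)}$~\cite{CL} for graphs, and polynomial-time algorithms for restricted classes of tournaments~\cite{RS,Neuen}. We use none of these results.

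\emph{(Techniques)} The automorphism sampler and the idea of cutting its distribution at a threshold are from~\cite{Sch}. Random thresholds are used in the same way in~\cite{ILPS}. Treating abelian chief factors by derivations is standard in computational group theory~\cite{CNW}. Affine actions and diagonal subgroups are also used to pass through chief factors in the recent quantum algorithm of~\cite{ADS}. Our case distinctions for non-abelian factors follow those in the O'Nan--Scott theorem~\cite{AS} and in Aschbacher's theorem~\cite{Asch}.

\section{Group-theoretic tools}\label{sec:tools}

Groups act on the right, and $\Gamma^\Xi$ is the permutation group induced by $\Gamma$ on a $\Gamma$-set $\Xi$. A group is \emph{semisimple} if it is a direct product of non-abelian simple groups. Subgroups of a quotient of a permutation group are given by generators of their preimages. Logarithms are binary. A randomized algorithm receives an error bound $\varepsilon$, may take time polynomial in $1/\varepsilon$, and is stopped if it exceeds its time bound.

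We use the following two theorems without further mention.

\begin{theorem}[see \cite{Luks82,Kantor,KL,Ronyai,Luks93}]\label{thm:library}
For permutation groups and their quotients, the following can be computed in polynomial time.
\begin{enumerate}
\item Orders, membership, random elements, normal closures, kernels and point stabilizers of actions, images and preimages under actions, and subgroups of polynomial index that are given by a membership test.
\item A chief series through a given normal subgroup, the socle, the largest normal $r$-subgroup $O_r$, and centralizers of and intersections with normal subgroups.
\item A Sylow subgroup containing a given $r$-subgroup, and the normalizer of a Sylow subgroup of a normal subgroup.
\end{enumerate}
The same holds for $P\cap\Aut_\Gamma(x)$ if $P\le\Sym(\Omega)$ is an $r$-group. Over fields of polynomial size it also holds for composition series and isomorphisms of modules, and for the radical and the Wedderburn decomposition of matrix algebras.
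\end{theorem}

\begin{theorem}[Kantor \cite{Kantor}; see also \cite{LM}]\label{thm:kantor}
There is a constant $c_0$ with the following property. Given a non-abelian simple section $T$ of $\Sym(n)$ with $|T|>n^{c_0}$, one can construct in polynomial time an isomorphism from $T$ onto
\begin{enumerate}
\item $\Alt(t)$ with $9\le t\le n$, or
\item a simple linear, symplectic, unitary or orthogonal group, given with its form on its natural module $W=F^t$, where $t\ge13$ and $|W|\le n^{c_0}$.
\end{enumerate}
\end{theorem}

The lower bounds on $t$ are obtained by enlarging $c_0$. We call $T$ \emph{small} if $|T|\le n^{c_0}$. Every finite simple group is generated by two elements, and $\Out(T)$ is solvable of order $O(\log|T|)$. In the first case of the theorem $\Aut(T)=\Sym(t)$. In the second case $\Aut(T)$ is induced by the semilinear similarities of the form, together with the inverse-transpose map if $T$ is linear~\cite[Chapter~2]{KlL}. It follows that the isomorphisms between two simple sections can be listed, modulo inner automorphisms, in polynomial time. For small groups one tries all images of a generating pair.

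We define a generating set $Y(T)$ of size $n^{O(1)}$ that is invariant under $\Aut(T)$. For small $T$ it is $T$ itself. For alternating $T$ it is the set of $3$-cycles. For classical $T$ it consists of the images of those elements $g$ of the quasisimple matrix group for which $g-1$ has rank at most~$6$. We treat $\Aut(T)$ as a permutation group on $Y(T)$.

For a group $B\ne1$ we define a subgroup $B^\flat$ as follows. If $O_r(B)\ne1$ for some prime $r$, take the least such $r$ and let $B^\flat=\{z\in Z(O_r(B))\mid z^r=1\}$. Otherwise let $B^\flat$ be the socle of $B$. Then $B^\flat$ is a non-trivial characteristic subgroup, and it is elementary abelian or semisimple.

Finally we recall Scott's lemma (see~\cite{AS}). A subgroup of a semisimple group that projects onto every simple factor is a direct product of full diagonal subgroups, one for each part of a partition of the factors.

\section{Normal subgroups from asymmetry tests}\label{sec:normal}

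In this section $G=\Aut_\Gamma(x)$ and $n=|\Omega|$. Following~\cite{Sch}, an \emph{invariant sampler} for $G$ is a procedure that draws from a distribution on $G\setminus\{1\}$ which is invariant under conjugation by $G$. The next lemma is the version for strings of~\cite[Lemma~8]{Sch}.

\begin{lemma}\label{lem:sampler}
If $G\ne1$, then an oracle for $\SA$ yields a polynomial-time invariant sampler for $G$.
\end{lemma}

\begin{proof}
Suppose that $\Aut_\Lambda(x)=1$ for some group $\Lambda$. A string $y$ is $\Lambda$-isomorphic to $x$ if and only if $\Aut_\Lambda(y)=1$ and the concatenation of $x$ and $y$ has a non-trivial automorphism in $\Lambda\wr\Sym(2)$. The oracle decides this. It also finds the isomorphism: test each coset of a point stabilizer of $\Lambda$, and continue in the successful coset. Thus we can compute $G\cap\Lambda\tau$ for every coset $\Lambda\tau\subseteq\Gamma$.

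Now choose a uniformly random ordering of $\Omega$, and let $\Gamma_i$ be the pointwise stabilizer of the first $i$ points. Use the oracle to find the largest $i$ with $G\cap\Gamma_i\ne1$. List $G\cap\Gamma_i$ by inspecting the at most $n$ cosets of $\Gamma_{i+1}$ in $\Gamma_i$, and return a uniformly random non-trivial element. Applying $g\in G$ to the ordering conjugates the list by $g$. So the distribution is invariant.
\end{proof}

The group generated by many samples need not be normal, because it may contain a rare element but miss its conjugates. We correct this in two steps.

\begin{theorem}\label{thm:normal}
Given $\Gamma$, $x$ and an invariant sampler for $G$, one can compute in randomized polynomial time a non-trivial normal subgroup of $G$ that is elementary abelian or semisimple.
\end{theorem}

\begin{proof}
Let $\ell=\lceil\log n!\rceil$. This bounds the length of every subgroup chain in $G$.

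\emph{(Subnormal subgroups)} Let $K$ be generated by $s$ samples and let $g$ be one more sample. Among any $s+1$ elements, at most $\ell$ lie outside the group generated by the others. Hence $\Pr(g\notin K)\le\ell/(s+1)$. The core $K_0$ of $K$ in $G$ is an intersection of at most $\ell+1$ conjugates of $K$, and all conjugates have the same measure under the sampler. Therefore
\[
\Pr(g\notin K_0)\le\eta:=\ell(\ell+1)/(s+1).
\]
Let $B$ be generated by the $K$-conjugates of $g$. If $g\in K_0$, then $B\trianglelefteq K_0\trianglelefteq G$. Let $S$ be a uniformly random minimal normal subgroup of $B^\flat$. Then $S$ is simple, its distribution is $G$-invariant, and it is subnormal in $G$ with probability at least $1-\eta$.

Let $\nu$ be the distribution of $S$ conditioned on being subnormal. It is also $G$-invariant. The number of draws of $S$ needed below does not depend on $s$. So for polynomially large $s$ we may assume, with error at most $\varepsilon/3$, that we draw from $\nu$.

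\emph{(Heavy events)} Consider the following events under $\nu$.
\begin{itemize}
\item For a non-abelian simple subnormal subgroup $T$ of $G$, the event $S=T$.
\item For a prime $r\le n$ and distinct $u,v\in\Omega^2$, the event $E(r,u,v)$ that $|S|=r$ and $v\in u^S$.
\end{itemize}
The groups $T$ generate their direct product, so there are at most $k=\ell+n^5$ events. Choose $\theta$ uniformly from $[1/(4k),1/(2k)]$, and call an event \emph{heavy} if its probability is at least $\theta$. The set of heavy events is $G$-invariant.

With probability at least $1-\varepsilon/3$, no event has a probability within $\varepsilon/(24k^2)$ of $\theta$. In that case, by Hoeffding's inequality, polynomially many draws identify the heavy events and give a witness $S$ for each, with error at most $\varepsilon/3$. The other events have total probability at most $1/2$. So there is a group $S_0$ in the support of $\nu$ for which only heavy events occur.

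\emph{(The normal subgroup)} If some event $S=T$ is heavy, we return the product of all such $T$. Otherwise $S_0$ has prime order. For each prime $r\le n$ let $\sim_r$ be the equivalence relation on $\Omega^2$ generated by the pairs $(u,v)$ for which $E(r,u,v)$ is heavy. Let $G_r$ consist of the elements of $G$ that preserve every class of $\sim_r$. Since $\sim_r$ is $G$-invariant, $G_r$ is normal in $G$. For $r=|S_0|$ it contains $S_0$.

To compute $G_r$, observe that the witnesses of order $r$ are subnormal in $G$ and hence lie in $O_r(G)$. Compute a Sylow $r$-subgroup $P$ of $\Sym(\Omega)$ containing them. Every class of $\sim_r$ lies in a $P$-orbit, so $G_r$ preserves all orbits of $P$ on $\Omega^2$. By Wielandt's theorem that the $2$-closure of an $r$-group is an $r$-group~\cite{Wielandt}, we get $G_r\le P$. Thus $G_r$ is the stabilizer of a string on $\Omega^2$ in the $r$-group $P\cap G$, and we can compute it. We return $G_r^\flat$ for some $r$ with $G_r\ne1$.
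\end{proof}

For graphs and for tournaments, the sampler of~\cite{Sch} needs only the respective asymmetry oracle. So Theorem~\ref{thm:normal} applies with these oracles too, and strengthens~\cite[Theorem~9]{Sch}.

\section{Probes from strings}\label{sec:probes}

From now on $\Gamma\le\Sym(\Omega)$ and $n=|\Omega|\ge2$. All modules are over prime fields $\F_p$ with $p\le n$. An irreducible $\F_p\Gamma$-module \emph{occurs in} a $\Gamma$-set $\Xi$ if it is a composition factor of the permutation module $\F_p\Xi$. A \emph{derivation} into a module $V$ is a map $\delta\colon\Gamma\to V$ with
\[
\delta(\gamma\gamma')=\delta(\gamma)\gamma'+\delta(\gamma').
\]
It is given by its values on the generators. Its zero set is a subgroup, denoted $\Gamma_\delta$. If $\Gamma$ acts on an affine space over $V$ and $f$ is a point of this space, then $\delta(\gamma)=f^\gamma-f$ is a derivation and $\Gamma_\delta$ is the stabilizer of $f$.

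A \emph{probe} consists of an irreducible module $U$, a non-zero derivation $\delta\colon\Gamma\to U$, and a $\Gamma$-set $\Xi$ in which $U$ occurs. Its \emph{size} is $|\Xi|$, and its \emph{kernel} is the kernel $C_\Gamma(U)$ of the action on $U$. The kernel can be computed, since $U$ is a chief factor of the permutation group $\F_p\Xi\rtimes\Gamma$.

\begin{lemma}\label{lem:probe}
\begin{enumerate}
\item Given a non-zero derivation $\delta$ into a module whose composition factors all occur in $\Xi$, one can compute a probe $(U,\delta',\Xi)$ with $\Gamma_\delta\le\Gamma_{\delta'}$ in which $U$ is one of these factors.
\item Given a subset $X$ of a $\Gamma$-set $\Xi$ that is not $\Gamma$-invariant, one can compute a probe $(U,\delta',\Xi)$ such that $\Gamma_{\delta'}$ contains the stabilizer of $X$.
\item For every probe $(U,\delta,\Xi)$, each normal subgroup $K$ of $\Gamma$ with $K\le\Gamma_\delta$ lies in $C_\Gamma(U)$.
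\end{enumerate}
\end{lemma}

\begin{proof}
Since $\delta(\gamma)\gamma'=\delta(\gamma\gamma')-\delta(\gamma')$, the span of $\delta(\Gamma)$ is a submodule. It is generated by the values on the generators. Composing $\delta$ with a map from this submodule onto an irreducible quotient proves Part~1. For Part~2, apply Part~1 to $\gamma\mapsto\mathbf 1_X\gamma-\mathbf 1_X\in\F_2\Xi$.

In Part~3, write $\gamma k=k'\gamma$ with $k,k'\in K$. Then $\delta(\gamma)k=\delta(\gamma k)=\delta(k'\gamma)=\delta(\gamma)$, and the vectors $\delta(\gamma)$ span $U$.
\end{proof}

We will repeatedly need to make a normal subgroup act trivially without enlarging the set. Let $\Lambda\le\Sym(\Xi)$, and let $N$ be an elementary abelian normal $p$-subgroup of $\Lambda$. Each $N$-orbit $O$ is an affine space with translation group $N^O$. Define
\[
\Xi_N=\{(O,a)\mid O\in\Xi/N,\ a\in N^O\},\qquad V_N=\bigoplus_{O\in\Xi/N}N^O .
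\]
The group $\Lambda$ acts on both by conjugation, and $N$ acts trivially. We have $|\Xi_N|=|\Xi|$.

\begin{lemma}\label{lem:linear}
The kernel of $\Lambda$ on $\Xi_N$ is $\Lambda\cap V_N$. The module $V_N$ is a quotient of $\F_p\Xi_N$. The modules $\F_p\Xi$ and $\F_p\Xi_N$ have the same composition factors.
\end{lemma}

\begin{proof}
An element acts trivially on $\Xi_N$ exactly if it fixes each $O$ and centralizes $N^O$. A regular abelian group is its own centralizer, which gives the first statement. The map $(O,a)\mapsto a$ gives the second. An element of order prime to $p$ that fixes $O$ acts affinely on $O$, and it fixes the barycenter of any of its cycles there. So it has equally many fixed points on $O$ and on $N^O$. The two permutation modules therefore have the same Brauer character.
\end{proof}

\begin{lemma}\label{lem:faithful}
Let $U$ be an irreducible $\F_p\Gamma$-module and $C=C_\Gamma(U)$.
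\begin{enumerate}
\item Given a $\Gamma$-set $\Xi$ in which $U$ occurs, one can compute in polynomial time a $\Gamma$-set of size at most $|\Xi|$, with kernel exactly $C$, in which $U$ occurs.
\item If $U$ is given as a chief factor of $\Gamma$, one can compute such a $\Gamma$-set of size at most $n$.
\end{enumerate}
\end{lemma}

\begin{proof}
We maintain a subgroup $\Lambda$ with $\Lambda C=\Gamma$ and a $\Lambda$-set $\Xi$. Note that $U$ is irreducible for $\Lambda$. Initially $\Lambda=\Gamma$.

For Part~1 we keep the property that $U$ occurs in $\Xi$. It implies that the kernel of $\Xi$ lies in $C$. As long as $(C\cap\Lambda)^\Xi\ne1$, choose in this group a minimal normal subgroup $N$ of $\Lambda^\Xi$.
\begin{itemize}
\item If $N$ is non-abelian, replace $\Lambda$ by the preimage of the normalizer of a non-trivial Sylow subgroup of $N$. By the Frattini argument $\Lambda C=\Gamma$ still holds.
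\item If $N$ is a $p$-group, replace $\Xi$ by $\Xi_N$. By Lemma~\ref{lem:linear} the module $U$ still occurs.
\item If $N$ is abelian of order prime to $p$, replace $\Xi$ by $\Xi/N$. Taking $N$-fixed vectors is exact, and it turns $\F_p\Xi$ into $\F_p(\Xi/N)$. So $U$ still occurs.
\end{itemize}
Each step at least halves $|\Lambda^\Xi|$. At the end $\Xi$ is a faithful set for $\Lambda/(C\cap\Lambda)\cong\Gamma/C$.

For Part~2 we start with $\Xi=\Omega$ and keep the property that $U$ is $\Lambda$-isomorphic to a chief factor of $\Lambda^\Xi$. As long as $U$ does not occur in $\Xi$, choose any minimal normal subgroup $N$ of $\Lambda^\Xi$. If $N$ is non-abelian, then $U$ is a chief factor of $\Lambda^\Xi/N$ by the Jordan--H\"older theorem. In particular $N$ centralizes $U$, and the Frattini step above preserves our conditions. If $N$ is abelian, then by Lemma~\ref{lem:linear} every chief factor inside the kernel on $\Xi_N$ occurs in $\Xi$. So $U$ is a chief factor of $\Lambda^{\Xi_N}$, and we replace $\Xi$ by $\Xi_N$. Again each step at least halves $|\Lambda^\Xi|$. Once $U$ occurs in $\Xi$, we continue as in Part~1.
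\end{proof}

For an elementary abelian group $H$ acting on $\Xi$, let $\widehat H\le\Sym(\Xi)$ be the direct product of the groups $H^O$ over all $H$-orbits $O$. We call $H$ \emph{stable on $\Xi$} if $\Gamma^\Xi$ normalizes $\widehat H$. Equivalently, $\Gamma$ permutes the $H$-orbits and respects their structures as affine spaces.

The following lemma contains the only use of the oracle.

\begin{lemma}\label{lem:oracle}
Given a probe $(U,\delta,\Xi)$ with kernel $C$ and an oracle for $\SA$, one can compute in randomized polynomial time either the group $\Gamma_\delta$, or a subgroup $H\le\Gamma/C$ that is normalized by $\Gamma_\delta$ and satisfies one of the following.
\begin{enumerate}
\item $H$ is semisimple and not normal in $\Gamma/C$.
\item $H$ is elementary abelian and not stable on a computed $\Gamma/C$-set of size at most $|\Xi|$.
\end{enumerate}
\end{lemma}

\begin{proof}
The restriction of $\delta$ to $C$ is a homomorphism with $\delta(c^\gamma)=\delta(c)\gamma$. So $\delta(C)$ is $U$ or $0$. If it is $U$, find for each generator $\gamma$ of $\Gamma$ an element $c\in C$ with $\delta(\gamma c)=\delta(\gamma)+\delta(c)=0$. These products, together with the kernel of $\delta|_C$, generate $\Gamma_\delta$.

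So let $\delta(C)=0$. Then $\delta$ is a derivation of $\Gamma/C$. By Lemma~\ref{lem:faithful} we may assume that $\Gamma/C$ is faithful on $\Xi$. Write $U=U_1/U_0$ with submodules $U_0<U_1\le\F_p\Xi$. The permutations
\[
(a,\xi)\longmapsto\bigl(a+v(\xi^\gamma),\,\xi^\gamma\bigr),\qquad
\gamma\in\Gamma/C,\quad v\in U_1,\quad v+U_0=\delta(\gamma),
\]
of $\F_p\times\Xi$ form a group $\widetilde\Gamma$, because $\delta$ is a derivation. It is generated by a basis of $U_0$ and one lift of each generator of $\Gamma$. An element stabilizes the set $\{0\}\times\Xi$ exactly if $v=0$. So the stabilizer of this set in $\widetilde\Gamma$ is a copy of $\Gamma_\delta/C$.

If the oracle reports that this stabilizer is trivial, then $\Gamma_\delta=C$. Otherwise Lemma~\ref{lem:sampler} and Theorem~\ref{thm:normal} give a normal subgroup $H\ne1$ of $\Gamma_\delta/C$ that is semisimple or elementary abelian. By Part~3 of Lemma~\ref{lem:probe} it is not normal in $\Gamma/C$.

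It remains to exclude that $H$ is an elementary abelian $r$-group that is stable on $\Xi$. In that case $M=(\Gamma/C)\cap\widehat H$ is an abelian normal $r$-subgroup of $\Gamma/C$, which contains $H$ and has the same orbits. Since $U$ is faithful and irreducible, $M$ fixes no non-zero vector of $U$. Hence $r\ne p$. Averaging over $H$ and averaging over $M$ are the same operator on $\F_p\Xi$, and therefore on $U$. So $H$ fixes no non-zero vector of $U$ either. But for $a\in M$ and $h\in H$ we have
\[
\delta(a)h=\delta(ah)=\delta(ha)=\delta(a).
\]
Thus $\delta(M)=0$, which contradicts Part~3 of Lemma~\ref{lem:probe}.
\end{proof}

\section{Marks for simple groups}\label{sec:marks}

We want to enclose the normalizer of the group $H$ in a proper subgroup. For a simple group we do this by attaching to each subgroup an object, called its \emph{mark}, whose conjugacy problem is easy.

\begin{lemma}\label{lem:marks}
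Let $T$ be a non-abelian simple section of $\Sym(n)$. To every $A\le\Aut(T)$ with $A\ne1$ and $\Inn(T)\not\le A$ one can assign an element $o(A)$ of an $\Aut(T)$-set such that
\begin{enumerate}
\item $o(A^\alpha)=o(A)^\alpha$ for all $\alpha\in\Aut(T)$,
\item $T$ does not fix $o(A)$, and
\item given $A$ and $B$, the set $\{g\in T\mid o(A)^g=o(B)\}$, which is empty or a coset, can be computed in randomized time polynomial in $n$.
\end{enumerate}
\end{lemma}

\begin{proof}
We identify $T$ with $\Inn(T)$. A non-trivial subgroup of $\Aut(T)$ normalized by $T$ contains $T$. So for small $T$ we can take $o(A)=A$ and search exhaustively.

For the other groups we use a group $T^*\ge T$ that acts on the marks, with $|T^*:T|\le n^{O(1)}$. To prove Part~3 it suffices to find \emph{one} element of $T^*$ that maps a given $T^*$-conjugate of a mark to a given mark, if there is one. Indeed, choose $g\in T^*$ uniformly, write $o^g$ in a normal form, and find $h$ with $o^{gh}=o$. (As normal forms we use echelon bases and lexicographically first strong generating sets.) Given $o^g$, the element $h$ is independent of $g$. So $gh$ is uniform in the stabilizer of $o$ in $T^*$, and polynomially many such elements generate it. The resulting coset can be intersected with $T$, since $T$ has polynomial index.

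\medskip
\emph{(Alternating groups)} Let $T=\Alt(t)$, $T^*=\Sym(t)$ and $M=A^\flat$.

If $M$ is intransitive, the mark is its orbit partition. Two partitions are conjugate exactly if their parts have the same sizes.

If $M$ is transitive and abelian or simple, the mark is $M$. A conjugating permutation is obtained from any isomorphism that maps a point stabilizer to a point stabilizer. In the abelian case every isomorphism does so. In the simple case we try all isomorphisms modulo inner ones.

Otherwise $M=S_1\times\dots\times S_j$ is transitive and semisimple with $j\ge2$. Let $M_\omega$ be a point stabilizer, and let $P$ be the product of its projections to the $S_i$. If $M_\omega<P<M$, the mark is the block system corresponding to $P$, which does not depend on $\omega$. If not, $M_\omega$ is a direct product along a canonical partition of the factors. This is the partition into singletons if $P=M_\omega$, and the partition from Scott's lemma if $P=M$.

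If this partition has at least two parts, it decomposes the domain as a Cartesian product, and the mark is the set of coordinate partitions. Such marks are conjugate exactly if their factors have the same sizes. If it has one part, then $M_\omega$ is a full diagonal subgroup and the mark is $M$. For two such groups with the same $j$, any isomorphism of the first factors extends along the diagonals and gives a conjugating permutation.

None of these marks is fixed by $\Alt(t)$.

\medskip
\emph{(Classical groups: reduction to linear maps)} We first replace $A$ by a canonical subgroup $A_0\ne1$ of $\Aut(T)\cap\PGL(W)$ that does not contain $T$. If $A\cap\PGL(W)\ne1$, we take this group. Otherwise the semilinear elements of $A$ form a cyclic group. Let $\langle\alpha\rangle$ be its subgroup of least prime order if it is non-trivial, and let $\langle\alpha\rangle=A$, of order~$2$, if it is trivial. Put
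\[
A_0=\langle y\in Y(T)\mid y^\alpha=y\rangle<T.
\]
We must show that $A_0\ne1$. If $\alpha$ is not semilinear, it is a polarity. It then commutes with the isometries of a non-degenerate reflexive sesquilinear form on $W$.

If $\alpha$ is semilinear, let $F_0$ be the fixed field of its field automorphism. Since the norm $F\to F_0$ is surjective, $\alpha$ has a lift of the same order, whose fixed vectors form a space $W_0$ with $W=F\otimes_{F_0}W_0$. By Hilbert's Theorem~90, a non-zero multiple of the form defining $T$ takes values in $F_0$ on $W_0$. (For linear $T$ this is the zero form.) The isometries of this restriction extend to isometries of $W$ that commute with $\alpha$.

In both situations, take two non-commuting isometries that act on a $6$-dimensional orthogonal summand and fix its complement pointwise. Their commutator gives a non-trivial element of $Y(T)$ fixed by $\alpha$.

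\medskip
\emph{(Classical groups: the marks)} For linear $T$ let $T^*=\PGL(W)$. Otherwise let $\beta$ be the non-degenerate bilinear or Hermitian form of $T$, and let $T^*$ be its projective isometry group. For orthogonal groups in characteristic~$2$ we use the polar form, so that $T^*$ is symplectic. In all cases $|T^*:T|\le|W|^{O(1)}$.

Let $M=A_0^\flat$, and let $\mathcal A\le\End_F(W)$ be the $F$-span of the preimage of $M$. Then $\mathcal A\ne F$. If there is a form, then $M$ consists of similarities, so $\mathcal A$ is closed under the adjoint map $*$ of $\beta$. The group $\Aut(T)$ acts on $\End_F(W)$ by ring automorphisms and anti-automorphisms. The following four constructions commute with this action.

(Case 1: $\mathcal A$ is not semisimple.) Let $I$ be the last non-zero power of its radical. The mark is the flag $WI\le\ker I$. A duality exchanges the roles of the two members. For linear $T$, flags are classified by their dimensions. If there is a form, then $\ker I=(WI)^\perp$. So $WI$ is totally isotropic, and extending bases to hyperbolic pairs gives a conjugating isometry whenever the dimensions agree. The mark is not fixed by $T$, since $T$ is irreducible.

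(Case 2: $\mathcal A$ is semisimple but not simple.) The mark is the set of its central primitive idempotents, that is, a direct decomposition of $W$. If there is a form, then $*$ permutes these idempotents. So $W$ is an orthogonal sum of non-degenerate summands and of dual pairs of totally isotropic summands. We find a conjugating element by matching dimensions and isometry types. The mark is not fixed by $T$, since $T$ preserves no proper direct decomposition of $W$.

(Case 3: $\mathcal A$ is simple and $\mathcal A\ne\End_F(W)$.) The centralizer of $\mathcal A$ is simple and different from $F$, and the dimensions of the two algebras multiply to $t^2$. The mark $\mathcal S$ is the smaller of the two, and $\mathcal A$ in case of a tie. Then $|\mathcal S|\le|W|$. A finite simple algebra is generated by two elements. So there are at most $|W|^2$ isomorphisms of $F$-algebras from $\mathcal S$ to another mark $\mathcal S'$. If $T$ normalized $\mathcal S$, it would centralize it, since $|T|>|W|^2$. This is impossible because $T$ is absolutely irreducible.

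We try every isomorphism $\mathcal S\to\mathcal S'$. By the Skolem--Noether theorem it is induced by some $g\in\GL(W)$, which we compute as a module isomorphism. This settles the linear case. The other elements inducing it are the products $bg$, where $b$ is a unit of the centralizer $\mathcal B$ of $\mathcal S$. Such a product is an isometry exactly if $bub^*=1$, where $u=gg^*$. Since $\mathcal B$ is closed under $*$, this requires $u\in\mathcal B$.

Identify $\mathcal B$ with a full matrix algebra over a finite field. The involution takes the form $b^*=J\bar b^{\mathsf T}J^{-1}$, where the bar is a field automorphism of order at most~$2$ and $\bar J^{\mathsf T}=\pm J$. Our equation becomes $b(uJ)\bar b^{\mathsf T}=J$. Since $u^*=u$, it asks for a congruence between two symmetric, alternating or (skew-)Hermitian matrices over a finite field. We solve it by bringing both into normal form.

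(Case 4: $\mathcal A=\End_F(W)$.) The mark is $M$. Suppose that $M$ is abelian. Lifts of its elements are eigenvectors for the conjugation action of $M$. Their characters are distinct, because a lift that is centralized by $M$ is scalar. So $|M|\le t^2$. If instead $M$ is semisimple with $j$ factors, then $W$ is a tensor product of $j$ spaces of dimension at least~$2$. So $j\le\log t$.

In either case $M$ is generated by at most $2\log t$ elements. Moreover $t\le\log|W|$, so the number of isomorphisms to another mark, modulo inner ones, is at most $(\log|W|)^{O(\log t)}\le|W|^{O(1)}$. Inner automorphisms can be ignored, since a semisimple $M$ lies in $T$. For each isomorphism we try the at most $|F|^{2\log t}\le|W|^2$ ways to lift the images of the generators to matrices, and solve the linear equations for an intertwiner. By Schur's lemma it is unique up to a scalar, and we test whether it belongs to $T^*$.
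\end{proof}

\section{Advances from normal subgroups of stabilizers}\label{sec:advance}

Let $K\trianglelefteq\Gamma$ and $H\le\Gamma/K$, and let $N_\Gamma(H)$ be the preimage in $\Gamma$ of the normalizer of $H$. An \emph{advance} for $H$ is either
\begin{itemize}
\item a proper subgroup of $\Gamma$ that contains $N_\Gamma(H)$, or
\item a probe $(U,\delta,\Xi)$ with $N_\Gamma(H)\le\Gamma_\delta$ whose kernel properly contains $K$.
\end{itemize}
Its size is $0$ in the first case and $|\Xi|$ in the second. An advance for the image of $H$ in a further quotient is also an advance for $H$. By Lemma~\ref{lem:probe}, we get an advance from any $\Gamma$-set whose kernel properly contains $K$, together with a subset that is invariant under $N_\Gamma(H)$ but not under $\Gamma$.

We now compute advances for the groups returned by Lemma~\ref{lem:oracle}. Since this will be iterated, the sizes must not accumulate. Below, $c\ge1$ is a sufficiently large absolute constant, and $n$ is always the degree of $\Gamma$ on $\Omega$. In the proofs we write $\bar\Gamma$ for the quotient under consideration.

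\begin{lemma}\label{lem:nonabelian}
Let $N$ be a non-abelian minimal normal subgroup of $\Gamma/K$, and let $H\le\Gamma/K$ be a subgroup that does not centralize $N$. Suppose that $H$ is abelian, or that $H$ is not normal but $HN$ is. Then an advance for $H$ of size at most $n^c$ can be computed in randomized polynomial time.
\end{lemma}

\begin{proof}
Write $N=T_1\times\dots\times T_m$. The group $\bar\Gamma$ permutes the indices transitively, and $N$ fixes them. So we are done whenever $H$ canonically determines a non-empty proper set of indices. Let $A_i\le\Aut(T_i)$ be the group induced by $N_H(T_i)$. We may assume that each of the conditions $A_i=1$ and $\Inn(T_i)\le A_i$ holds for all $i$ or for none.

We construct a set $\mathcal M$ of marks, each attached to one factor or to two factors. It will be invariant under $N_\Gamma(H)$ but not under $N$.

(Case 1: $A_i\ne1$ and $\Inn(T_i)\not\le A_i$.) Let $\mathcal M$ consist of the marks $o(A_i)$ from Lemma~\ref{lem:marks}. Here we identify $T_i$ with $T_1$ by an element of $\bar\Gamma$. By Part~1 of that lemma, the choice does not matter.

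(Case 2: $\Inn(T_i)\le A_i$ and $H\cap N=1$.) Then $H$ is not abelian, so $M=HN/N$ is normal in $\bar\Gamma/N$. Let $M_i$ be the stabilizer of the index $i$ in $M$. The isomorphism $M\cong H$ gives homomorphisms $\varphi_i\colon M_i\to\Aut(T_i)$ with image $A_i$. These are the marks, and $\bar\Gamma$ acts on such homomorphisms by transport of structure. An element of $N$ conjugates $\varphi_i$ by its $i$-th coordinate. So the stabilizer of $\mathcal M$ in $N$ is trivial.

The kernel of a homomorphism $M_i\to\Aut(T_i)$ whose image contains $\Inn(T_i)$ is the centralizer of a chief factor of $M_i$. By the Jordan--H\"older theorem there are at most $\log n!$ possible kernels. Two such homomorphisms with the same kernel differ by conjugation with a unique element of $\Aut(T_i)$. We can read off this element from the preimage of $\Inn(T_i)$ and test whether it is inner.

(Case 3: $A_i=1$, or $\Inn(T_i)\le A_i$ and $H\cap N\ne1$.) We define a non-discrete partition of the indices, and isomorphisms $\theta_{ij}\colon T_i\to T_j$ within each part, such that $\theta_{ij}\theta_{jk}=\theta_{ik}$.

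If $A_i=1$, the parts are the $H$-orbits, and $\theta_{ij}$ is induced by any element of $H$ that maps $i$ to $j$. The partition is not discrete because $H$ does not centralize $N$. In the other situation, the projection of $H\cap N$ to $T_i$ is $A_i$-invariant, so it is $1$ or $T_i$. We may assume that it is $T_i$ for all $i$. Also $H\cap N\ne N$, since otherwise $H=HN$ would be normal. Scott's lemma now gives the partition and the maps.

The marks are the maps $\theta_{ij}$ with $i\ne j$. Two isomorphisms $T_i\to T_j$ are $N$-conjugate exactly if they differ by an inner automorphism. The stabilizer of $\mathcal M$ in $N$ is the corresponding product of diagonal subgroups.

\emph{(The advance)} In all three cases we can compute the stabilizer of $\mathcal M$ in $N$. We can also decide $N$-conjugacy of two $\bar\Gamma$-conjugates of marks and find a conjugating element. These conjugates form at most $m^4\,|\Out(T_1)|\log n!\le n^c$ orbits under $N$. So we can list the $\Gamma$-set $\Xi$ of these $N$-orbits, on which $N$ acts trivially. Let $X\subseteq\Xi$ consist of the orbits that meet $\mathcal M$. If $X$ is not $\Gamma$-invariant, it gives an advance.

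Suppose that $X$ is $\Gamma$-invariant. Then for every $\gamma\in\bar\Gamma$ we can find $a\in N$ with $\mathcal M^{\gamma a}=\mathcal M$. In Cases~1 and~2 there is one mark for each factor, and we choose the coordinates of $a$ independently. In Case~3 we pick an index $i$ in each part and put $a_i=1$. For the other indices $j$ of the part we choose $a_j$ so that the maps $T_i\to T_j$ agree. The remaining maps then agree by compatibility.

The products $\gamma a$ for the generators $\gamma$, together with the stabilizer of $\mathcal M$ in $N$, generate the stabilizer of $\mathcal M$ in $\bar\Gamma$. Its preimage is a proper subgroup containing $N_\Gamma(H)$.
\end{proof}

\begin{lemma}\label{lem:semisimple}
If $H\le\Gamma/K$ is semisimple and not normal, then an advance for $H$ of size at most $n^c$ can be computed in randomized polynomial time.
\end{lemma}

\begin{proof}
Go up a chief series until the image of $H$ is about to become normal. Thus we may assume that $H$ is not normal in $\bar\Gamma$, but $HN$ is normal for a minimal normal subgroup $N$.

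Let $N$ be non-abelian. If $H$ centralized $N$, then $H=C_{HN}(N)$ would be normal. So Lemma~\ref{lem:nonabelian} applies.

Let $N$ be a $p$-group. Then $H\cap N=1$. Let $Y$ be the union of the sets $Y(T)$ over the simple factors $T$ of $HN/N$, chosen compatibly on conjugate factors. This is a $\Gamma$-set of size $n^{O(1)}$ that generates $HN/N$. The maps $f\colon Y\to HN$ with $f(y)N=y$ for all $y$ form an affine space over the module $N\otimes\F_pY$ of all maps $Y\to N$. The group $\bar\Gamma$ acts on this space by $f^\gamma(y^\gamma)=f(y)^\gamma$.

Exactly one such map takes its values in $H$, and these values generate $H$. So its stabilizer is the normalizer of $H$, and it defines a non-zero derivation $\delta$ with $\Gamma_\delta=N_\Gamma(H)$. By Part~2 of Lemma~\ref{lem:faithful}, the module $N$ occurs in a $\Gamma$-set $\Delta$ with $|\Delta|\le n$. Hence all composition factors of $N\otimes\F_pY$ occur in $\Delta\times Y$. The group $N$ acts trivially on them, so Lemma~\ref{lem:probe} gives an advance.
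\end{proof}

\begin{lemma}\label{lem:abelian}
If $H\le\Gamma/K$ is elementary abelian and not stable on a given $\Gamma/K$-set $\Xi$, then an advance for $H$ of size at most $\max\{|\Xi|,n^c\}$ can be computed in randomized polynomial time.
\end{lemma}

\begin{proof}
We pass to $\bar\Gamma=\Gamma^\Xi$ and to the image of $H$, which is a non-trivial $r$-group for some prime $r$. We apply the first of the following cases that fits.

(Case 1: the normal closure $Q$ of $H$ is abelian.) Then $Q$ is elementary abelian, and it acts trivially on $\Xi_Q$. The set $\{(O,a)\in\Xi_Q\mid a\in H^O\}$ is invariant under $N_\Gamma(H)$. It determines $\widehat H$, so it is not $\Gamma$-invariant. This gives an advance of size $|\Xi|$.

(Case 2: $\bar\Gamma$ has no abelian minimal normal subgroup.) Then the socle of $\bar\Gamma$ has trivial centralizer. So some minimal normal subgroup is not centralized by $H$, and Lemma~\ref{lem:nonabelian} applies.

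In the remaining cases we fix an abelian minimal normal subgroup $N$, say a $p$-group.

(Case 3: $H$ is not stable on $\Xi_N$.) We start again with $\Xi_N$ in place of $\Xi$. The size stays the same and the kernel grows, so this happens at most $\log n!$ times.

From now on $H$ is stable on $\Xi_N$. Let $N_0=\bar\Gamma\cap V_N$ be the kernel on $\Xi_N$. Let $M$ consist of the elements of $\bar\Gamma$ that act on $\Xi_N$ as elements of the group $\widehat H$ formed on $\Xi_N$. Then $M$ is normal in $\bar\Gamma$ and contains $HN_0$. The quotient $M/N_0$ is an elementary abelian $r$-group, and $M$ and $H$ have the same orbits on $\Xi_N$.

(Case 4: $p\ne r$.) Compute a Sylow $r$-subgroup $Q$ of $M$ that contains $H$, so that $M=N_0\rtimes Q$. We claim that $Q$ is unique. Suppose that $H\le Q^a$ with $a\in N_0$. For $h\in H$, the elements $h$ and $aha^{-1}$ lie in $Q$ and agree modulo $N_0$. So they are equal, and $H$ centralizes $a$. An element of $\bar\Gamma$ centralizes $a$ exactly if it stabilizes the subset $\{(O,a|_O)\mid O\in\Xi/N\}$ of $\Xi_N$. Since $M$ and $H$ stabilize the same subsets, $M$ centralizes $a$. Thus $Q^a=Q$.

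It follows that $N_\Gamma(H)\le N_\Gamma(Q)$. The abelian group $Q$ is not normal, since Case~1 did not apply. So $N_\Gamma(Q)$ is an advance. We can compute it because $Q$ is a Sylow subgroup of a normal subgroup.

(Case 5: $p=r$.) Now $M$ is a normal $p$-subgroup, so it centralizes the minimal normal subgroup $N$. Hence $E=HN$ is elementary abelian. It is not stable on $\Xi$, since otherwise $H$ would lie in the abelian normal subgroup $\bar\Gamma\cap\widehat E$ and Case~1 would apply.

Each $E$-orbit $P$ is an affine space with translation group $E^P$. Its quotient $P/N$ is an $H$-orbit on $\Xi/N$, and it is an affine space with translation group $H^{P/N}$. We regard $\Xi/N$ as the subset $\{(O,1)\}$ of $\Xi_N$. Since $H$ is stable there, $\bar\Gamma$ permutes the sets $P$ and respects the affine structures of the quotients $P/N$.

A \emph{section} chooses one point in each $N$-orbit. The sections form an affine space over $V_N$ on which $\bar\Gamma$ acts. Call a section \emph{flat} if it is an affine map $P/N\to P$ for every $P$. For an $N$-orbit $O\subseteq P$, restriction identifies $N^P$ with $N^O$. The flat sections then form a coset of
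\[
V_0=\{v\in V_N\mid O\mapsto v_O\text{ is an affine map }P/N\to N^P\text{ for every }P\}.
\]
This space is defined in terms of $N$ and the affine spaces $P/N$ only. So it is a $\bar\Gamma$-submodule. The coset of flat sections is therefore a point of an affine space over $V_N/V_0$. It is fixed by $N_\Gamma(H)$, and so it defines a derivation $\delta$ with $N_\Gamma(H)\le\Gamma_\delta$.

We claim that $\delta\ne0$. A flat section $f$ gives affine coordinates $P\cong P/N\times N^P$ for all $P$. Suppose that $f^\gamma$ is also flat. In the coordinates given by $f$ and $f^\gamma$, the map $\gamma\colon P\to P^\gamma$ is the product of an affine map and a linear map, so it is affine. If this held for all $\gamma$, then $E$ would be stable on $\Xi$. This proves the claim.

By Lemma~\ref{lem:linear} the composition factors of $V_N/V_0$ occur in $\Xi_N$, on which $N$ acts trivially. So Lemma~\ref{lem:probe} gives an advance of size $|\Xi|$.
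\end{proof}

\section{Computing the automorphism group from asymmetry tests}\label{sec:main}

\begin{theorem}\label{thm:main}
There is a randomized algorithm with an oracle for $\SA$ that, given $\Gamma\le\Sym(\Omega)$, a string $x$ on $\Omega$ and $\varepsilon>0$, computes generators of a subgroup of $\Aut_\Gamma(x)$. With probability at least $1-\varepsilon$ this subgroup is $\Aut_\Gamma(x)$. The running time is polynomial in the input length and $\log(1/\varepsilon)$.
\end{theorem}

\begin{algorithm}[ht]
\caption{Computing the automorphism group of a string with an asymmetry oracle}\label{alg:main}
\begin{algorithmic}[1]
\REQUIRE A group $\Gamma\le\Sym(\Omega)$, a string $x$ on $\Omega$, and an oracle for $\SA$.
\ENSURE Generators of $\Aut_\Gamma(x)$.
\WHILE{some color class $X$ of $x$ is not $\Gamma$-invariant}
\STATE $R\leftarrow$ the probe obtained from $X$ by Lemma~\ref{lem:probe}
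\WHILE{$R$ is a probe $(U,\delta,\Xi)$}
\STATE Apply Lemma~\ref{lem:oracle} to $R$.
\IF{the result is $\Gamma_\delta$}
\STATE $R\leftarrow\Gamma_\delta$
\ELSE
\STATE $R\leftarrow$ an advance for the resulting group $H$ (Lemma~\ref{lem:semisimple} or~\ref{lem:abelian})
\ENDIF
\ENDWHILE
\STATE $\Gamma\leftarrow R$
\ENDWHILE
\RETURN $\Gamma$
\end{algorithmic}
\end{algorithm}

\begin{proof}
We run Algorithm~\ref{alg:main}. Let $G=\Aut_\Gamma(x)$ and $\ell=\lceil\log n!\rceil$. Assume first that no randomized subroutine errs.

\emph{(Correctness)} We maintain $G\le\Gamma$. The first probe satisfies $G\le\Gamma_\delta$. If a probe $\delta$ is replaced by a probe $\delta'$, then $\Gamma_\delta\le N_\Gamma(H)\le\Gamma_{\delta'}$. So the inner loop ends with a proper subgroup of $\Gamma$ that contains $G$. When the outer loop ends, $\Gamma$ fixes $x$, and hence $\Gamma=G$.

\emph{(Running time)} The outer loop has at most $\ell$ iterations, since $\Gamma$ decreases. We keep its generating set of size $O(n^2)$ by sifting. The inner loop has at most $\ell+1$ iterations, since the kernel of the probe increases. The first probe has size $n$. By Lemmas~\ref{lem:oracle}, \ref{lem:semisimple} and~\ref{lem:abelian}, all later probes have size at most $n^c$. So there is one polynomial that bounds the time of every iteration.

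\emph{(Error probability)} Give each of the $O(\ell^2)$ calls an inverse polynomial error bound, so that the total error is at most $1/2$. Discard a run that exceeds its time bound or returns a permutation outside $G$. Repeat $\lceil\log(1/\varepsilon)\rceil$ times, and return the group generated by all results.
\end{proof}

\begin{corollary}
\begin{enumerate}
\item There is a randomized polynomial-time Turing reduction with one-sided error from $\SI$ to $\SA$. In particular there is one from $\GI$ to $\SA$.
\item Coset intersection, and the computation of set stabilizers, intersections and centralizers in permutation groups, reduce in randomized polynomial time to deciding whether two permutation groups intersect trivially.
\item For all these problems it suffices to have an oracle that finds the isomorphism between two strings which are promised to be isomorphic and asymmetric under a given group.
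\end{enumerate}
\end{corollary}

\begin{proof}
Two strings are $\Gamma$-isomorphic exactly if their concatenation has an automorphism in $\Gamma\wr\Sym(2)$ that exchanges the two halves. Theorem~\ref{thm:main} returns only genuine automorphisms, so the error is one-sided. This proves Part~1.

The problems in Part~2 reduce to $\SI$~\cite{Luks93}. Moreover $\Aut_\Gamma(x)$ is the intersection of $\Gamma$ with the product of the symmetric groups on the color classes.

For Part~3 we simulate the oracle for $\SA$. Let $\Gamma=\Gamma_0\ge\dots\ge\Gamma_n=1$ be a chain of point stabilizers. Suppose that $\Aut_\Gamma(x)\ne1$, and let $i$ be largest with $\Aut_{\Gamma_i}(x)\ne1$. Then for some coset $\Gamma_{i+1}\tau\ne\Gamma_{i+1}$ in $\Gamma_i$, the strings $x$ and $x^{\tau^{-1}}$ are isomorphic and asymmetric under $\Gamma_{i+1}$. So we try all $i$ and all cosets, and check the answers.
\end{proof}

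For an asymmetric string the map $\gamma\mapsto x^\gamma$ is injective. Thus Part~3 reduces isomorphism of arbitrary graphs to hidden shift problems over permutation groups. Such an encoding was known for asymmetric graphs~\cite{CW}.

\section{Discussion and open problems}

Isomorphism and asymmetry are equivalent under randomized reductions for strings, with no assumption on the groups. The reduction also respects restrictions on composition factors. Every non-abelian composition factor of a queried group is a section of the input group. So the equivalence holds within every class of groups that is defined by forbidding certain non-abelian simple sections.

The main open question is still whether $\GI$ reduces to $\GA$. By Theorem~\ref{thm:main}, it would now suffice to reduce one asymmetry problem to another, namely $\SA$ to $\GA$. Only the instances arising in Lemma~\ref{lem:oracle} matter. The difficulty is to describe the submodule $U_0$ by a small graph. Gadgets for linear equations can have automorphisms that act only on their auxiliary vertices, and these destroy asymmetry.

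A second question is whether the reduction from $\SI$ to $\SA$ can be made deterministic. The essential use of randomness is in Section~\ref{sec:normal}, so we ask for a deterministic way to find a non-trivial normal subgroup of $\Aut_\Gamma(x)$ with an asymmetry oracle.

Finally, one may ask for an analogous theorem on equivalence of linear codes. We represented each object by a point of an affine space, and we do not know how to do this for a subspace in polynomial dimension.

\begin{thebibliography}{99}\small

\bibitem{ADS} S.~Arunachalam, A.~Dutt, and L.~Schatzki. Graph isomorphism in parameterized quantum polynomial time. arXiv:2612.37693, 2026.

\bibitem{Asch} M.~Aschbacher. On the maximal subgroups of the finite classical groups. \emph{Invent. Math.} 76:469--514, 1984.

\bibitem{AS} M.~Aschbacher and L.~Scott. Maximal subgroups of finite groups. \emph{J. Algebra} 92:44--80, 1985.

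\bibitem{Babai} L.~Babai. Graph isomorphism in quasipolynomial time. In \emph{STOC}, 684--697, 2016.

\bibitem{CNW} F.~Celler, J.~Neub\"user, and C.~R.~B.~Wright. Some remarks on the computation of complements and normalizers in soluble groups. \emph{Acta Appl. Math.} 21:57--76, 1990.

\bibitem{CL} M.~Chen and G.~Li. Graph isomorphism in $2^{o(\log^2 n)}$ time via common extensions of local bijections. arXiv:2612.35979, 2026.

\bibitem{CW} A.~M.~Childs and P.~Wocjan. On the quantum hardness of solving isomorphism problems as nonabelian hidden shift problems. \emph{Quantum Inf. Comput.} 7:504--521, 2007.

\bibitem{HJ} M.~Hajiaghayi and M.~JafariRaviz. Deterministic $n^{O(\log n)}$ graph isomorphism algorithm via inherited decompositions. arXiv:2611.01399, 2026.

\bibitem{Hoffmann} C.~M.~Hoffmann. Subcomplete generalizations of graph isomorphism. \emph{J. Comput. Syst. Sci.} 25:332--359, 1982.

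\bibitem{ILPS} R.~Impagliazzo, R.~Lei, T.~Pitassi, and J.~Sorrell. Reproducibility in learning. In \emph{STOC}, 2022.

\bibitem{Kantor} W.~M.~Kantor. Sylow's theorem in polynomial time. \emph{J. Comput. Syst. Sci.} 30:359--394, 1985.

\bibitem{KL} W.~M.~Kantor and E.~M.~Luks. Computing in quotient groups. In \emph{STOC}, 524--534, 1990.

\bibitem{KlL} P.~Kleidman and M.~Liebeck. \emph{The Subgroup Structure of the Finite Classical Groups}. Cambridge University Press, 1990.

\bibitem{KST} J.~K\"obler, U.~Sch\"oning, and J.~Tor\'an. \emph{The Graph Isomorphism Problem: Its Structural Complexity}. Birkh\"auser, 1993.

\bibitem{Luks82} E.~M.~Luks. Isomorphism of graphs of bounded valence can be tested in polynomial time. \emph{J. Comput. Syst. Sci.} 25:42--65, 1982.

\bibitem{Luks93} E.~M.~Luks. Permutation groups and polynomial-time computation. In \emph{Groups and Computation}, DIMACS Series 11, 139--175, 1993.

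\bibitem{LM} E.~M.~Luks and T.~Miyazaki. Polynomial-time normalizers. \emph{Discrete Math. Theor. Comput. Sci.} 13(4):61--96, 2011.

\bibitem{Miyazaki} T.~Miyazaki. On the complexities of intersection problems in permutation groups. \url{https://www.cs.trincoll.edu/~miyazaki/beijing.pdf}.

\bibitem{Neuen} D.~Neuen. FPT isomorphism test for $F$-free tournaments. arXiv:2609.24804, 2026.

\bibitem{RS} S.~Ra{\ss}mann and P.~Schweitzer. Isomorphism of tournaments with bounded VC dimension. arXiv:2608.14486, 2026.

\bibitem{Ronyai} L.~R\'onyai. Computing the structure of finite algebras. \emph{J. Symbolic Comput.} 9:355--373, 1990.

\bibitem{Sch} P.~Schweitzer. A polynomial-time randomized reduction from tournament isomorphism to tournament asymmetry. In \emph{ICALP}, 2017. arXiv:1704.08529.

\bibitem{Wielandt} H.~Wielandt. \emph{Permutation Groups Through Invariant Relations and Invariant Functions}. Lecture notes, Ohio State University, 1969.

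\end{thebibliography}
\end{document}
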